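\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Diophantine sets over finitely generated commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

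\begin{abstract}
We extend the theorem of Davis, Putnam, Robinson and Matiyasevich to all finitely generated integral domains: over such a ring, a set is Diophantine if and only if it is computably enumerable. More generally, over an infinite finitely generated commutative ring, all computably enumerable sets are positive existential exactly when the space of non-maximal prime ideals is connected and the nilradical is a torsion group. We also treat affine domains of positive dimension over finitely generated fields of characteristic zero. As an application, every finitely generated commutative ring is singled out among all such rings by one $\exists\forall\exists$-sentence.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
A set of tuples of integers which can be listed by an algorithm is always the projection of the set of integer solutions of a polynomial equation. This theorem of Davis, Putnam, Robinson and Matiyasevich \cite{DPR,Mat} is best known for implying that Hilbert's Tenth Problem is unsolvable, but it says much more: it identifies everything that equations over $\ZZ$ can express. One may ask for the same over any ring in which it is possible to calculate, and the first candidates are the finitely generated commutative rings. Let $A$ be such a ring. A subset of $A^m$ is \emph{listable} (or computably enumerable) if an algorithm lists its elements, written as polynomials in generators of $A$. It is \emph{Diophantine} if it is a coordinate projection of the solution set in $A$ of a finite system of polynomial equations with coefficients in $A$, and \emph{positive existential} if it is a finite union of Diophantine sets. Positive existential sets are listable. Following Pasten \cite{Pas}, we say that $A$ has the \emph{DPRM property} if the converse holds for every $m$.

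Two consequences of this property are understood for all infinite finitely generated rings. The first is the unsolvability of Hilbert's Tenth Problem, which always holds, by the work of Koymans and Pagano \cite{KP} and of Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS}, combined with a reduction due to Eisentr\"ager \cite{Eis}. This reduction passes to a quotient of dimension one, and so does not describe the Diophantine subsets of $A$ itself. The second is bi-interpretability with $(\NN,{+},{\times})$. Aschenbrenner, Kh\'elif, Naziazeno and Scanlon \cite{AKNS} determined when this holds; the infinite integral domains are among the examples. It makes every listable set first-order definable. But the definitions recognize an element of $A$ by its values at \emph{all} points of a variety, and so they involve universal quantifiers. Pasten \cite{Pas} showed that the DPRM property essentially amounts to positive existential bi-interpretability with $\NN$ and, pointing to \cite{AKNS}, raised the problem of classifying the finitely generated structures which have it.

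We solve this problem for commutative rings. It turns out that the universal quantifiers can always be removed. Write $\Spec^\circ(A)$ for the space of non-maximal prime ideals of $A$, with the Zariski topology.

\begin{theoremA}
Over a finitely generated integral domain, the Diophantine sets are exactly the listable sets. For an arbitrary infinite finitely generated commutative ring $A$, the following are equivalent:
\begin{enumerate}
\item $A$ has the DPRM property;
\item $A$ is bi-interpretable with $\NN$;
\item $\Spec^\circ(A)$ is connected, and the nilradical of $A$ is annihilated by a positive integer.
\end{enumerate}
When these conditions hold, every listable set is Diophantine if and only if $0$ and $1$ are the only idempotents of $A$.
\end{theoremA}

\noindent
The equivalence of (2) and (3) is the main theorem of \cite{AKNS}; our contribution is that they imply (1). For example, in a finitely generated integral domain, every finitely generated subring is Diophantine, and so is the graph of every endomorphism and of every derivation. Taking complements and projections, one also sees that for $A$ as in (3) and $n\geq 1$, the sets defined in $A$ by $\Sigma_n$-formulas are precisely the $\Sigma^0_n$-sets of the arithmetical hierarchy.

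In characteristic zero the proof uses integrality with respect to only one variable, and this gives a second result.

\begin{theoremB}
Let $k$ be a finitely generated field of characteristic zero, and let $A$ be an integral domain which is a finitely generated $k$-algebra but not a field. Then the Diophantine sets over $A$ are exactly the listable sets.
\end{theoremB}

\noindent
After two preliminary sections, integral domains are treated in Section~\ref{sec:domains}. The argument runs as follows. Leaving aside subrings of number fields, we regard $A$ as a ring of functions on an affine curve, with coordinate $t$, over a field generated by indeterminates $s_1,\dots,s_e$. A function on this curve is determined by a bound on its poles together with its residue modulo one polynomial of larger degree. Congruences are Diophantine, so the first task is to bound poles by Diophantine conditions (Section~\ref{sec:valuations}). In characteristic zero we use a local-global principle for Pfister forms. In characteristic~$p$ we give an elementary argument based on the periodic points of the Cartier operator; it needs no resolution of singularities, even for $p=2$. These bounds make the truncation of polynomials in $t$ a Diophantine operation. We then show that every polynomial in $s_1,\dots,s_e,t$ can be read off, by two truncations, from the product of a polynomial in $t$ alone with $e$ geometric sums. Section~\ref{sec:general} passes from integral domains to arbitrary rings.

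It is also proved in \cite{AKNS} that each finitely generated commutative ring is determined, among such rings, by a single sentence. In Section~\ref{sec:QFA} we use Theorem~A to find sentences of a simple shape.

\begin{cor*}
For every finitely generated commutative ring $A$ there is an $\exists\forall\exists$-sentence which holds in a finitely generated commutative ring $B$ if and only if $B\cong A$.
\end{cor*}

\noindent
Several cases of Theorems A and B were known. Denef \cite{DenZT} treated $\ZZ[t]$, and Zahidi \cite{Zah} the polynomial rings over the integers of a totally real number field; both bound polynomials by means of sums of squares. Demeyer proved the DPRM property for $\FF_q[t]$ in \cite{Dem07}, and for polynomial rings in one variable over number fields and suitable subrings of them in \cite{Dem10}. Miller and Shlapentokh \cite{MS} treated rings of $S$-integers in function fields of curves over number fields. For rings of algebraic integers the property follows from \cite{KP,ABHS}. To our knowledge, no general result was available in higher dimension. We rely on \cite{KP,ABHS,Dem07,Shl93} for finitely generated domains of dimension one.

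We also borrow several techniques. Pell equations were brought to rings of functions by Denef \cite{DenPell}; see \cite{MBS} for later developments. The use of quadratic forms to detect poles comes from \cite{DenPell,KR}, and is developed for higher Pfister forms in \cite{DP,BDD}. The use of Artin--Schreier equations to control Frobenius powers is due to Pheidas \cite{Phe}, and the approximation of polynomials by products of cyclotomic polynomials to Demeyer \cite{Dem10}. The reductions in Sections~\ref{sec:general} and~\ref{sec:QFA} are modeled on those of \cite{AKNS}.

\medskip
\noindent
Our method depends on divisibility, and does not apply to fields. The DPRM property has recently been announced for $\QQ$ (see \cite{BB} and the references in \cite{Fehm}) and for $\FF_q(t)$ \cite{PV,Fehm}. On the other hand, $\RR[t]$ is not Diophantine over $\RR(t)$ \cite{Kol}. By Theorem~B, if $k$ is a finitely generated field of characteristic zero, then $k(t)$ has the DPRM property exactly when the following has a positive answer.

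\begin{question}
Is $k[t]$ Diophantine over $k(t)$?
\end{question}

\subsection*{Notations and conventions}
All rings are commutative and have a unit, and $0\in\NN$. Formulas are in the language $\{0,1,{+},{-},{\times}\}$, and may contain parameters except in Section~\ref{sec:QFA}. We write ``f.g.''\ for ``finitely generated'' and ``p.e.''\ for ``positive existential.'' The p.e.\ sets are those defined by p.e.\ formulas, that is, formulas built from equations using $\wedge$, $\vee$ and $\exists$.

Elements of a f.g.\ ring or a f.g.\ field are named by expressions in fixed generators, and equality of the elements so named is decidable. A map from $\NN^m$ to such a structure is \emph{computable} if an algorithm produces names for its values. A nonempty set is listable iff it is the range of a computable map. These notions do not depend on the generators. For $A$ as in Theorem~B they refer to the fraction field of $A$, in which $A$ is listable. A valuation $v$ on a field $K$ has valuation ring $\cO_v$ and residue field $Kv$.

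\section{Preliminaries: Diophantine Sets}\label{sec:diophantine}

\subsection{Unions}
The difference between p.e.\ sets and Diophantine sets is accounted for by idempotents.

\begin{lemma}\label{lem:unions}
If $0$ and $1$ are the only idempotents of a nonzero ring $A$, then every p.e.\ set over $A$ is Diophantine. If $A$ has another idempotent, then $\{0,1\}$ is not Diophantine.
\end{lemma}

\begin{proof}
In the first case, the disjunction of two systems $P_i=0$ and $Q_j=0$ is equivalent to the existence of $u$ with $u^2=u$, $uP_i=0$ and $(1-u)Q_j=0$ for all $i$, $j$. In the second case $A=A_1\times A_2$ with nonzero factors. Every Diophantine subset of $A$ then has the form $X_1\times X_2$, and $\{0,1\}$ does not.
\end{proof}

\subsection{Auxiliary variables}\label{sec:auxiliary}
\emph{For the remainder of this section, $A$ is an infinite f.g.\ integral domain or a ring as in Theorem~B, and $K$ is its fraction field.}

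Moret-Bailly \cite{MB} proved that the set of nonzero elements of a noetherian integral domain is p.e., provided the domain is not local henselian. Our $A$ is not local, so $A\setminus\{0\}$ is Diophantine. Writing elements of $K$ as fractions, we may therefore use inequations in Diophantine definitions over $A$, as well as variables ranging over $K$. Using coordinates, we may also let variables range over a fixed finite extension of $K$, or over a fixed f.g.\ $A$-submodule of such an extension. We do so without further comment.

\subsection{Counters}
A \emph{counter} for $A$ is an injective map $\nu\colon\NN\to A$ such that $\nu(X)\subseteq A^m$ is Diophantine for every listable $X\subseteq\NN^m$. Once a counter is fixed, we call a subset of $\NN^m\times A^n$ Diophantine if its image in $A^{m+n}$ is, and we call a map $\NN^m\to A$ Diophantine if its graph is. The Diophantine maps include the constant ones. They are closed under sums, products, exact division by nowhere vanishing Diophantine maps, and substitution of computable maps $\NN^l\to\NN^m$.

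A f.g.\ subring $R$ of $A$ is \emph{coded} if every computable map $\NN\to R$ is Diophantine. For instance, if $A$ has characteristic zero and $\ZZ$ is Diophantine over $A$, then by \cite{DPR,Mat} the inclusion $\NN\to A$ is a counter, and $\ZZ$ is coded.

\begin{lemma}\label{lem:coded}
Suppose $A$ has a counter and a coded subring $R$ such that $K$ has finite degree over the fraction field of $R$. Then $A$ has the DPRM property.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_r\in A$ be a basis of $K$ over the fraction field of $R$, and let $f\colon\NN\to A$ be computable. By searching we obtain computable maps $a_0,\dots,a_r\colon\NN\to R$ with $a_0(n)\neq 0$ and $a_0(n)f(n)=\sum_{i\geq 1}a_i(n)\omega_i$. So $f$ is Diophantine. Hence the range of every computable map $\NN\to A^m$ is Diophantine.
\end{proof}

\section{Preliminaries: Valuations}\label{sec:valuations}

\noindent
\emph{In this section $K$ is a f.g.\ field of transcendence degree $d\geq 1$ over its prime field.} By a \emph{prime divisor} of $K$ we mean a valuation $v$ with value group $\ZZ$, trivial on the prime field, such that $Kv$ is f.g.\ of transcendence degree $d-1$. Completing a model of $Kv$ at a smooth closed point gives an embedding
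\begin{equation}\label{eq:flag}
Kv\ \subseteq\ \kappa((\xi_2))\cdots((\xi_d)),
\end{equation}
where $\kappa$ is a finite extension of the prime field and $\xi_2,\dots,\xi_d\in Kv$. We shall construct Diophantine conditions which bound the pole of an element at $v$, and which are satisfied by an explicit supply of rational functions.

\subsection{Pfister forms}
\emph{In this subsection $K$ has characteristic zero.} For an integer $a$ which is not a square in $K$, let $H_a$ be the intersection of all valuation rings of $K$ in whose residue field $a$ is not a square. This is a subring of $K$.

\begin{lemma}\label{lem:holomorphy}
For $i=1,\dots,m$ let $x_i\in K$, and let $P_i\in\ZZ[X]$ be monic of degree $n_i$. If $f\in\ZZ[X_1,\dots,X_m]$ has degree at most $2n_i$ in each $X_i$, then
$$f(x_1,\dots,x_m)\Big/\prod_i\big(P_i(x_i)^2-a\big)\ \in\ H_a.$$
\end{lemma}

\begin{proof}
If $a$ is not a square in $Kw$, then $w\big(P_i(x_i)^2-a\big)=2n_i\min\{0,w(x_i)\}$.
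\end{proof}

\noindent
We write $\Pf{c_1,\dots,c_m}$ for the Pfister form $\bigotimes_i\langle 1,-c_i\rangle$; see \cite{Lam} for the elementary facts used below. Call $(a,b)$ \emph{admissible} if $b=pp'$ is a product of two distinct odd primes, and $a$ is a prime congruent to $1$ modulo $8$ which is a quadratic nonresidue modulo both $p$ and $p'$. By Dirichlet's Theorem, such an $a$ exists for any $p$, $p'$. By quadratic reciprocity, $\Pf{a,b}$ is then anisotropic over $\QQ_p$ and $\QQ_{p'}$, and isotropic over all other completions of $\QQ$. We need the following local-global principle.

\begin{theorem}[Kato; Jannsen, Kerz--Saito, Dittmann--Pop]\label{thm:LGP}
Let $(a,b)$ be admissible, let $c_1,\dots,c_d\in K^\times$, and suppose that $\varphi=\Pf{a,b,c_1,\dots,c_d}$ is anisotropic over $K$. Then $\varphi$ is anisotropic over the completion of $K$ at a valuation $w$ with value group $\ZZ$ such that either
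\begin{enumerate}
\item $Kw$ has positive characteristic; or
\item $d\geq 2$, $w$ is a prime divisor, and some $w(c_i)$ is odd.
\end{enumerate}
\end{theorem}

\noindent
For $d=1$ this follows from \cite[Theorem~0.8(2) and Proposition~5.2]{Kato}. For $d\geq 2$ it is a case of \cite[Proposition~3.4]{DP}, which rests on \cite{Jan,KS}. In the terminology of \cite{DP}, the field $K$ has dimension $d+1$ and $\varphi$ is $\QQ$-nice. (The statement there uses the henselization at $w$, over which the same forms are anisotropic as over the completion.)

\begin{cor}\label{cor:LGP}
Under the same hypotheses, $\varphi$ is anisotropic over some henselian valued field $E\supseteq K$ whose residue characteristic is a prime dividing $b$.
\end{cor}

\begin{proof}
It suffices to find such an $E$ of positive residue characteristic $\ell$. Indeed, $E$ then contains the henselization of $\QQ$ at $\ell$, over which $\Pf{a,b}$ must be anisotropic, and so $\ell\mid b$.

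We use induction on $d$. In case (1) of the theorem, the completion will do. In case (2), multiplying entries by squares and using $\Pf{x,y}\cong\Pf{x,-xy}$, we arrange that $\pi:=c_d$ has value $1$ and the other $c_i$ have value $0$. Identify the completion with $Kw((\pi))$. Over this field $\varphi\cong\psi\perp-\pi\psi$, where $\psi=\Pf{a,b,\overline{c_1},\dots,\overline{c_{d-1}}}$. So $\psi$ is anisotropic over $Kw$, and by induction also over a henselian valued field $E'\supseteq Kw$ of positive residue characteristic. Take $E=E'((\pi))$ with the composite valuation.
\end{proof}

\begin{prop}\label{prop:char 0}
For each prime divisor $v$ of $K$ there are an integer $a$, not a square in $K$, and a set $S$, Diophantine over $K$, such that $H_a\subseteq S\subseteq\cO_v$.
\end{prop}

\begin{proof}
With $\kappa$ as in \eqref{eq:flag}, take an odd prime $p$ such that $\kappa$ embeds into $\QQ_p$, and an admissible pair $(a,b)$ with $p\mid b$. Let $c_2,\dots,c_d\in\cO_v$ lift $\xi_2,\dots,\xi_d$, and put $\psi=\Pf{a,b,c_2,\dots,c_d}$. Since $\Pf{a,b}$ is anisotropic over $\kappa$, the reduction of $\psi$ is anisotropic over $Kv$ by \eqref{eq:flag}. In particular $a$ is not a square in $K$. Choose $\pi$ with $v(\pi)=1$ and put $c=\pi/(\pi^2-a)$. Then $v(c)=1$, and $c\in H_a$ by Lemma~\ref{lem:holomorphy}. For $h\in K$ let
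$$u_h=1+bch^2,\qquad \varphi_h=\psi\otimes\Pf{u_h}=\psi\perp -u_h\psi.$$
Here $u_h\neq 0$, as $v(bch^2)$ is odd for $h\neq 0$. Let $S$ be the set of $h$ for which $\varphi_h$ is isotropic over $K$; it is Diophantine.

If $v(h)<0$, then $v(u_h)$ is odd. Since $\psi$ has anisotropic reduction, $\varphi_h$ is anisotropic. Thus $S\subseteq\cO_v$.

Now let $h\in H_a$, and suppose that $\varphi_h$ is anisotropic. Take $E$ as in Corollary~\ref{cor:LGP}. Then $a$ is a unit and a nonsquare in $E$. The residue characteristic is odd, so by Hensel's Lemma $a$ is not a square in the residue field. Hence $c$ and $h$ lie in the valuation ring of $E$, while $b$ lies in its maximal ideal. So $u_h$ is a square in $E$, and $\varphi_h$ is isotropic over $E$, a contradiction.
\end{proof}

\subsection{The Cartier operator}
\emph{In this subsection $K$ has characteristic $p>0$.} A tuple $z=(z_1,\dots,z_d)$ is a separating transcendence basis of $K$ over $\FF_p$ iff the monomials $z^\alpha$ with $\alpha\in\{0,\dots,p-1\}^d$ form a basis of $K$ over $K^p$. In this case the form $\eta_z=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_d}{z_d}$ spans the $K$-vector space $\Omega^d_K$. The Cartier operator is an additive map $C\colon\Omega_K^d\to\Omega_K^d$ which for \emph{every} such $z$ is given by
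$$C\Big(\sum_\alpha g_\alpha^p z^\alpha\,\eta_z\Big)=g_0\,\eta_z\qquad(g_\alpha\in K);$$
see \cite[Theorem~7.2]{Katz}. Let $q=p^n$ with $n\geq 1$. Then $C^n(x^q\omega)=xC^n(\omega)$ for $x\in K$ and $\omega\in\Omega^d_K$. For $\gamma\in\NN^d$, the form $C^n(z^\gamma\eta_z)$ equals $z^{\gamma/q}\eta_z$ if $\gamma\in q\NN^d$, and is $0$ otherwise.

Fix a separating transcendence basis $y=(y_1,\dots,y_d)$, and put
$$\Delta_q=\prod_{i=1}^d\big(y_i^{q-1}-1\big).$$

\begin{lemma}\label{lem:periodic}
If $f\in\FF_p[y]$ has degree less than $q=p^n$ in each $y_i$, then $C^n$ fixes $(f/\Delta_q)\,\eta_y$.
\end{lemma}

\begin{proof}
We may assume $f=y^\beta$. From $(Y-1)^{q-1}=1+Y+\cdots+Y^{q-1}$ we get
$$y^\beta/\Delta_q=\Delta_q^{-q}\sum_{\gamma\in\{0,\dots,q-1\}^d}y^{\beta+(q-1)\gamma}.$$
The only exponent in this sum which lies in $q\NN^d$ is $q\beta$, obtained for $\gamma=\beta$.
\end{proof}

\begin{prop}\label{prop:char p}
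For each prime divisor $v$ of $K$ there are $\lambda,\pi\in K^\times$ and a set $S\subseteq K^2$, Diophantine over $K$, such that for all $q=p^n$ with $n\geq 1$:
\begin{enumerate}
\item if $f\in\FF_p[y]$ has degree less than $q$ in each $y_i$, then $(\pi^q,f/\Delta_q)\in S$;
\item if $(\pi^q,h)\in S$, then $v(\lambda h)\geq 0$.
\end{enumerate}
\end{prop}

\begin{proof}
Composing $v$ with the valuation on $Kv$ given by \eqref{eq:flag}, we obtain a valuation $w$ on $K$ with $\cO_w\subseteq\cO_v$, finite residue field, and value group $\Gamma=\ZZ^d$, ordered lexicographically. Choose $z_1,\dots,z_d\in K$ whose values form a basis of $\Gamma$, such that $\pi:=z_d$ has the least positive value. The monomials $z^\alpha$ with $\alpha\in\{0,\dots,p-1\}^d$ have distinct values modulo $p\Gamma$, so $z$ is a separating transcendence basis. Define $\lambda$ by $\eta_y=\lambda\eta_z$. Choose a $w$-unit $c$ whose residue is not of the form $r^p-r$ with $r\in Kw$.

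Let $S$ consist of the pairs $(\rho,h)$ such that either $h=0$ or, with $x:=c/(\lambda h)$, there are $x'\in K^\times$, $u\in K$ and $\theta\in\Omega^d_K$ satisfying
\begin{align}
\rho/(x')^p-\pi/x^p&=u^p-u,\label{eq:AS}\\
c\,(x'/x-1)\,\eta_z&=\theta-C\theta.\label{eq:Cartier}
\end{align}
Writing $\theta=g\eta_z$ with $g=\sum_\alpha g_\alpha^pz^\alpha$ turns \eqref{eq:Cartier} into the equation $c(x'/x-1)=g-g_0$. So $S$ is Diophantine.

For (1), let $h=f/\Delta_q\neq 0$ and $\rho=\pi^q$, and take $x'=x^q$. With $X=\pi/x^p$, the left side of \eqref{eq:AS} is $X^q-X$, so $u=\sum_{i<n}X^{p^i}$ solves \eqref{eq:AS}. The form $\omega=h\eta_y=(c/x)\eta_z$ is fixed by $C^n$, by Lemma~\ref{lem:periodic}. Hence the left side of \eqref{eq:Cartier} is
$$x^q\omega-x\omega=x^q\omega-C^n(x^q\omega),$$
and $\theta=\sum_{i<n}C^i(x^q\omega)$ solves \eqref{eq:Cartier}.

For (2), suppose that $(\pi^q,h)\in S$ and $w(\lambda h)<0$. Then $w(x)\geq w(\pi)>0$, so $w(\pi/x^p)$ is negative and not in $p\Gamma$, whereas $w(\pi^q/(x')^p)\in p\Gamma$. The value of the left side of \eqref{eq:AS} is thus the smaller of these two values. A negative value of $u^p-u$ lies in $p\Gamma$, so $w(\pi^q/(x')^p)<w(\pi/x^p)$, which gives $w(x'/x)>0$. Therefore $g-g_0$ is a $w$-unit with the same residue as $-c$.

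The nonzero summands $g_\alpha^pz^\alpha$ of $g$ have distinct values, so $w(g)$ is the least of these values. If $w(g)<0$, then $w(g_0)>w(g)$ and $w(g-g_0)<0$, which is false. So all summands lie in $\cO_w$, and those with $\alpha\neq 0$ have positive value. Taking residues gives $\overline{g_0}^{\,p}-\overline{g_0}=-\overline{c}$, contrary to the choice of $c$. Hence $\lambda h\in\cO_w\subseteq\cO_v$.
\end{proof}

\section{Integral Domains}\label{sec:domains}

\noindent
In view of Lemma~\ref{lem:unions}, the next theorem contains Theorem~B and the first assertion of Theorem~A.

\begin{theorem}\label{thm:domains}
Let $A$ be a f.g.\ integral domain or a ring as in Theorem~B. Then $A$ has the DPRM property.
\end{theorem}

\noindent
Over a finite ring every set is p.e. \emph{So we assume throughout this section that $A$ is infinite.} Let $\Lambda$ be its prime ring ($\ZZ$ or $\FF_p$), let $K$ be its fraction field, and let $d$ be the transcendence degree of $K$ over the prime field.

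If $d=0$, then $K$ is a number field and $A$ is a f.g.\ ring, and the theorem follows from known results. The integral closure of $A$ is a f.g.\ $A$-module, and equals the ring $\cO_{K,T}$ of $T$-integers for a finite set $T$ of primes. Each valuation ring of $K$ is Diophantine over $K$ \cite[Chapter~4]{Shl07}, so we may use variables ranging over the ring of integers $\cO_K$. Since $\ZZ$ is Diophantine over $\cO_K$ \cite{KP,ABHS}, it is Diophantine over $A$, and Lemma~\ref{lem:coded} applies with $R=\ZZ$. \emph{From now on $d\geq 1$.}

\subsection{The degree function}
Put $e=d-1$ and choose algebraically independent $s_1,\dots,s_e\in A$. In the situation of Theorem~B we let them include a transcendence basis of $k$; this is possible because $A$ is not a field. In positive characteristic we choose them so that $(s_1,\dots,s_e,t_0)$ is a separating transcendence basis of $K$ for some $t_0\in A$. Let $F$ be the fraction field of $\Lambda[s]=\Lambda[s_1,\dots,s_e]$. Then $K$ is a function field in one variable over $F$.

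\begin{lemma}\label{lem:t}
There is some $t\in A$ such that all elements of $A$ are integral over $F[t]$ and $(s_1,\dots,s_e,t)$ is a separating transcendence basis of $K$.
\end{lemma}

\begin{proof}
The localization of $A$ at $\Lambda[s]\setminus\{0\}$ is a f.g.\ $F$-algebra of dimension one. By Noether Normalization it is integral over $F[t_1]$ for some $t_1$, which we may take in $A$. In characteristic zero put $t=t_1$. In characteristic $p$ put $t=t_1^{pm}+t_0$. Then $dt=dt_0$. For large $m$ the functions $t$ and $t_1$ have the same set of poles, so $F[t]$ and $F[t_1]$ have the same integral closure in $K$.
\end{proof}

\noindent
Fix such a $t$, and put $R=\Lambda[s_1,\dots,s_e,t]$. Let $\cO$ be the integral closure of $F[t]$ in $K$, so that $R\subseteq A\subseteq\cO$. Let $\Sigma$ be the finite set of places of $K|F$ at which $t$ has a pole. Its members are prime divisors of $K$. For $f\in K^\times$ put
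$$\deg f=\max_{v\in\Sigma}\ v(f)/v(t),$$
and let $\deg 0=-\infty$. On $F[t]$ this is the degree in $t$. We have $\deg(f-g)\leq\max\{\deg f,\deg g\}$, and $\deg(fg)=\deg f+\deg g$ if $g\in F[t]$. An element $f\in\cO$ has no poles outside $\Sigma$. So if $\deg f\leq 0$, then $f$ is \emph{constant}, that is, algebraic over $F$; and if $\deg f<0$, then $f=0$. Applying this to $(f-f')/G$ gives:

\begin{lemma}\label{lem:unique}
Let $G\in R$ and $f,f'\in A$ with $\deg f,\deg f'<\deg G$. If $f\equiv f'\bmod GA$, then $f=f'$.
\end{lemma}

\subsection{A criterion}
A \emph{degree bound} is a relation $B\subseteq\NN\times A$ such that $B(n,f)$ implies $\deg f\leq n$, and such that the converse holds whenever $f\in R$.

\begin{prop}\label{prop:criterion}
Suppose $A$ has a counter for which
\begin{enumerate}
\item the map $n\mapsto x^n$ is Diophantine for each $x\in\{s_1,\dots,s_e,t\}$;
\item there is a Diophantine degree bound $B$; and
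\item $\Lambda[t]$ is coded.
\end{enumerate}
Then $A$ has the DPRM property.
\end{prop}

\begin{proof}
For $P\in R$ let $\tau_M(P)$ be the sum of the terms of $P$ of degree at most $M$ in $t$. By Lemma~\ref{lem:unique}, $\tau_M(P)$ is the only $g\in A$ with $B(M,g)$ and $g\equiv P\bmod t^{M+1}A$. Hence if $n\mapsto P_n\in R$ is Diophantine, then so is $(n,M)\mapsto\tau_M(P_n)$.

Let $f\in R$, and let $L\geq 2$ exceed the degree of $f$ in each variable. Write $f=\sum_\alpha c_\alpha(t)s^\alpha$ with $c_\alpha\in\Lambda[t]$ and $\alpha\in\{0,\dots,L-1\}^e$. The numbers $[\alpha]=\sum_{i=1}^e\alpha_iL^i$ are distinct multiples of $L$, all less than $M:=L^{e+1}$. Put
$$P=\sum_\alpha c_\alpha(t)\,t^{M-[\alpha]}\in\Lambda[t],\qquad
G=\prod_{i=1}^e\frac{1-s_i^Lt^{L^{i+1}}}{1-s_it^{L^i}}=\sum_\beta s^\beta t^{[\beta]}.$$
Then $PG=\sum_{\alpha,\beta}c_\alpha(t)s^\beta t^{M+[\beta]-[\alpha]}$. A summand with $\alpha\neq\beta$ involves only powers $t^j$ with $j<M$ or $j\geq M+L$. Therefore
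$$t^Mf=\tau_{M+L-1}(PG)-\tau_{M-1}(PG).$$
Now let $f$ depend computably on $n\in\NN$. Then we may take $L$, $M$ and $P$ to do so as well. As functions of $n$, the elements $G$ and $t^M$ are Diophantine by (1), and $P$ is Diophantine by (3). So $f$ is Diophantine. Thus $R$ is coded, and Lemma~\ref{lem:coded} applies.
\end{proof}

\noindent
To verify the hypotheses we use the polynomials $U_n\in\ZZ[X]$ given by $U_0=0$, $U_1=1$ and $U_{n+1}=XU_n-U_{n-1}$. The polynomial $U_{n+1}$ is monic of degree $n$, and
\begin{equation}\label{eq:Pell}
U_{n+1}^2-XU_{n+1}U_n+U_n^2=1.
\end{equation}
If $\varepsilon^2-x\varepsilon+1=0$ in some ring, then for $n\geq 1$ we have
\begin{equation}\label{eq:Lucas}
\varepsilon^n=U_n(x)\varepsilon-U_{n-1}(x),\qquad (\varepsilon-\varepsilon^{-1})\,U_n(x)=\varepsilon^n-\varepsilon^{-n}.
\end{equation}

\subsection{Characteristic zero}
\emph{In this subsection $\Lambda=\ZZ$.} For each $v\in\Sigma$ we fix $a_v$ and $S_v$ as in Proposition~\ref{prop:char 0}.

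The solutions of a Pell equation over $A$ may form a group of rank larger than one. We single out the powers of a given solution by their Taylor expansions.

\begin{lemma}\label{lem:Taylor}
Let $x\in R$ have positive degree, and let $\varepsilon$ be a root of $X^2-xX+1$ in an algebraic closure of $K$. There are an integer $c\geq 1$ and a Diophantine condition $\Phi(z,u)$ on $z\in A$ and $u\in A[\varepsilon]$ such that:
\begin{enumerate}
\item if $z$ is constant and $\Phi(z,u)$ holds, then $cz\in\ZZ$;
\item if $z\in\ZZ$, then $\Phi(z,u)$ holds iff $u=\varepsilon^z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K'=K(\varepsilon)$, and let $F'$ be the algebraic closure of $F$ in $K'$. The elements of $A[\varepsilon]$ are integral over $F[t]$, and $\varepsilon$ is a nonconstant unit of this ring. The divisor of any unit $u$ of $A[\varepsilon]$ is supported on the finitely many poles of $t$ in $K'$. Hence the differentials $du/u$ span a finite-dimensional $F'$-subspace $W$ of $\Omega_{K'|F}$.

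Let $\mathfrak P$ be a zero of $\varepsilon-1$. Then $x=\varepsilon+\varepsilon^{-1}$ is regular at $\mathfrak P$, hence so is $t$, and so is every element of $A[\varepsilon]$. Choose $m\geq 2$ such that no nonzero member of $W$ vanishes at $\mathfrak P$ to order $m-1$ or more. Put
$$E_z(X)=\sum_{j<m}\binom{z}{j}(X-1)^j.$$
Let $\Phi(z,u)$ say that $u$ is a unit of $A[\varepsilon]$ and that $m!\,\big(u-E_z(\varepsilon)\big)\in(\varepsilon-1)^mA[\varepsilon]$. By the Binomial Theorem, $\Phi(z,\varepsilon^z)$ holds for all $z\in\ZZ$.

Suppose $z$ is constant and $\Phi(z,u)$ holds. The polynomial $XE_z'(X)-zE_z(X)$ is divisible by $(X-1)^{m-1}$. So $du/u-z\,d\varepsilon/\varepsilon$ vanishes at $\mathfrak P$ to order at least $m-1$. This differential lies in $W$, and hence is zero. Comparing residues at a pole $\mathfrak Q$ of $\varepsilon$ gives $\ord_{\mathfrak Q}u=z\ord_{\mathfrak Q}\varepsilon$, which proves (1) with $c=-\ord_{\mathfrak Q}\varepsilon$. If moreover $z\in\ZZ$, then $u\varepsilon^{-z}$ lies in $F'$ and takes the value $1$ at $\mathfrak P$, so $u=\varepsilon^z$.
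\end{proof}

\noindent
Apply the lemma with $x=t$, and let $Z$ be the set of all $z\in A\cap\bigcap_{v\in\Sigma}S_v$ such that $\Phi(z,u)$ holds for some $u$. The elements of $Z$ are constant, and $\ZZ\subseteq H_{a_v}\subseteq S_v$ for each $v$. So $\ZZ\subseteq Z\subseteq\frac1c\ZZ$, and $\ZZ=cZ+\{0,\dots,c-1\}$ is Diophantine over $A$. We take the inclusion $\NN\to A$ as our counter. By part (2) of the lemma and \eqref{eq:Lucas}, the map $n\mapsto U_n(x)$ is Diophantine for each $x\in R$ of positive degree.

\begin{lemma}\label{lem:powers 0}
For $x\in\{s_1,\dots,s_e,t\}$, the map $n\mapsto x^n$ is Diophantine.
\end{lemma}

\begin{proof}
Let $n\geq 1$. Put $x_0=t$ and $x_i=t+s_i$ for $i=1,\dots,e$. For $v\in\Sigma$ let
$$g_{v,n}=\prod_{i=0}^e\big(U_{n+1}(x_i)^2-a_v\big),$$
an element of $R$ of degree $2nd$. The condition
\begin{equation}\label{eq:crude}
f/g_{v,n}\in S_v\quad\text{for all $v\in\Sigma$}
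\end{equation}
on $(n,f)$ is Diophantine, and implies $\deg f\leq 2nd$. It holds for $f=x^n$ by Lemma~\ref{lem:holomorphy}, since $x^n$ is an integer polynomial of total degree $n$ in $x_0,\dots,x_e$.

Put $L=2nd+1$, $\sigma=U_{L+1}(t)-U_{L-1}(t)$ and $G=x^2-\sigma x+1$. Then $\deg G\geq L$. If $\varepsilon+\varepsilon^{-1}=t$, then $\sigma=\varepsilon^L+\varepsilon^{-L}$, and so $U_j(\sigma)=U_{jL}(t)/U_L(t)$ for all $j$. Thus $G$, $U_n(\sigma)$ and $U_{n-1}(\sigma)$ are Diophantine functions of $n$. By \eqref{eq:Lucas}, applied in $R/GR$, the element $f=x^n$ satisfies
$$f\equiv U_n(\sigma)x-U_{n-1}(\sigma)\bmod GA.$$
By Lemma~\ref{lem:unique} it is the only $f\in A$ satisfying both this congruence and \eqref{eq:crude}.
\end{proof}

\begin{lemma}\label{lem:bound 0}
There is a Diophantine degree bound.
\end{lemma}

\begin{proof}
Let $B(n,f)$ say that for some $m\in\NN$ and all $v\in\Sigma$,
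$$\frac{f^2}{(t^{2n}-a_v)\prod_{i=1}^e(s_i^{2m}-a_v)}\ \in\ S_v.$$
This is Diophantine by Lemma~\ref{lem:powers 0}. The denominator has degree $2n$, so $B(n,f)$ implies $\deg f\leq n$. The converse for $f\in R$ follows from Lemma~\ref{lem:holomorphy}.
\end{proof}

\noindent
It remains to code $\ZZ[t]$. As in \cite{Dem10}, we begin with the divisors of $t^N-1$. This element may have more divisors in $A$ than in $\ZZ[t]$, and we exclude the new ones by taking norms. Call $P\in\ZZ[t]$ \emph{special} if $P(0)=1$ and $P$ divides $t^N-1$ for some $N\geq 1$.

\begin{lemma}\label{lem:special}
Every computable sequence of special polynomials is Diophantine.
\end{lemma}

\begin{proof}
The ring $\cO$ is a free $F[t]$-module of rank $r=[K:F(t)]$. Let $\Nm\colon\cO\to F[t]$ be the norm. If $f\equiv b\bmod(t-c)\cO$ with $b,c\in\ZZ$, then $\Nm(f)$ takes the value $b^r$ at $t=c$.

Given a special $P$, compute an $N$ with $P\mid t^N-1$. Let $\mathcal Q$ be the finite set of divisors of $(t^N-1)^r$ in $\overline{\QQ}[t]$ with constant term $1$. Compute an integer $c$ at which the members of $\mathcal Q$ take distinct values. We claim that $P$ is the only $f\in A$ such that
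$$f\mid t^N-1\ \text{in $A$},\quad B(\deg P,f),\quad f\equiv 1\bmod tA,\quad f\equiv P(c)\bmod (t-c)A.$$
This suffices, since the integers $N$, $\deg P$, $c$ and $P(c)$ are computed from $P$.

Clearly $P$ satisfies the conditions. If $f$ does, then $\Nm(f)$ belongs to $\mathcal Q$ and takes the value $P(c)^r$ at $c$, so $\Nm(f)=P^r$. Thus in $\cO$ the element $f$ divides both $P^r$ and $t^N-1$. As $t^N-1$ is squarefree, these two polynomials generate the ideal $PF[t]$, and so $P=fh$ with $h\in\cO$. Then $\Nm(h)=1$, so $h$ is a unit and $f/P\in\cO$. Since $\deg(f/P)\leq 0$, the element $f/P$ is constant. It is congruent to $1$ modulo $t\cO$, so $f=P$.
\end{proof}

\begin{lemma}\label{lem:Zt}
The subring $\ZZ[t]$ is coded.
\end{lemma}

\begin{proof}
Let $P\in\ZZ[t]$ depend computably on $n$. Replacing $P$ by $1+tP$, we may assume $P(0)=1$. Put $M=\deg P$. Successively compute integers $m_1,\dots,m_M$ with
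$$P\equiv\prod_{j=1}^M(1-t^j)^{m_j}\quad\text{in $\ZZ[t]/(t^{M+1})$.}$$
For $1\leq j\leq M$ and a prime $\ell>M$, the special polynomial $(1-t^{j\ell})/(1-t^j)$ is inverse to $1-t^j$ modulo $t^{M+1}$. The order of each of its roots is a multiple of $\ell$ dividing $j\ell$. So such polynomials with distinct $\ell$ are coprime, and their product is special. For each $j$ take $|m_j|$ of them, never using a prime twice. Collecting the factors according to the sign of $m_j$, we compute special $P_1$, $P_2$ with $PP_1\equiv P_2\bmod t^{M+1}$.

The polynomial $P_1$ is a unit modulo $t^{M+1}$. So by Lemma~\ref{lem:unique}, $P$ is the only $f\in A$ with $B(M,f)$ and $fP_1\equiv P_2\bmod t^{M+1}A$. By Lemma~\ref{lem:special}, this condition on $(n,f)$ is Diophantine.
\end{proof}

\noindent
Lemmas~\ref{lem:powers 0}, \ref{lem:bound 0} and~\ref{lem:Zt} are the hypotheses of Proposition~\ref{prop:criterion}. This proves Theorem~\ref{thm:domains} in characteristic zero.

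\subsection{Positive characteristic}
\emph{In this subsection $\Lambda=\FF_p$, so $A$ is a f.g.\ ring.} We use two published results. Shlapentokh \cite{Shl93} proved that $\FF_p[t]$ is Diophantine over its integral closure in a finite extension of $\FF_p(t)$, and Demeyer \cite{Dem07} proved that $\FF_p[t]$ has the DPRM property.

If $d=1$, then $F=\FF_p$ and $\cO$ is a f.g.\ $A$-module, so $\FF_p[t]$ is Diophantine over $A$. Hence $n\mapsto t^n$ is a counter for which $\FF_p[t]$ is coded, and Lemma~\ref{lem:coded} proves the theorem in this case. \emph{Now let $d\geq 2$.} For $x\in A$ transcendental over $\FF_p$, let $D_x$ be the ring of elements of $A$ which are algebraic over $\FF_p(x)$.

\begin{lemma}\label{lem:Dx}
The ring $D_x$, and every listable subset of $D_x^m$, is Diophantine over $A$.
\end{lemma}

\begin{proof}
A subring of $A$ of transcendence degree one over $\FF_p$ is f.g.\ \cite[Section~3.1]{AKNS}. So $D_x$ has the DPRM property by the case $d=1$, and it is enough to show that $D_x$ is Diophantine.

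Put $k_0=\FF_p(x)$, and let $A'$ be the $k_0$-algebra generated by $A$. It is integral over a polynomial ring over $k_0$. Let $V$ be the finite set of extensions to $K$ of the valuation given by minus the total degree on this polynomial ring. By considering minimal polynomials we see:
\begin{equation}\label{eq:algebraic}
\text{if $f\in A'$ and $v(f)\geq 0$ for all $v\in V$, then $f$ is algebraic over $k_0$.}
\end{equation}
The residue fields $Kv$ ($v\in V$) are f.g.\ over $k_0$. So the separable algebraic closures of $k_0$ in them embed into one finite Galois extension $k_1$ of $k_0$. Choose a prime of $\FF_p[x]$ which splits completely in $k_1$, and a nonconstant $\sigma\in\FF_p[x]$ such that $X^2-\sigma X+1$ is irreducible modulo this prime. (The quadratic extension of a finite field always has an element of norm $1$ outside the ground field.) This separable polynomial has no root in $k_1$, and hence none in any $Kv$.

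Consider the Diophantine set
$$W=\big\{b\in A\setminus\{0\}:\ a^2-\sigma ab+b^2=1\text{ for some $a\in A$}\big\}.$$
For $v\in V$ we have $v(a^2-\sigma ab+b^2)=2\min\{v(a),v(b)\}$, so $W\subseteq D_x$ by \eqref{eq:algebraic}. By \eqref{eq:Pell}, $W$ contains $U_n(\sigma)$ for all $n\geq 1$. Modulo any nonzero element of $\FF_p[x]$ the sequence $(U_n(\sigma))$ is purely periodic, and $U_0=0$. Every nonzero element of $D_x$ divides a nonzero element of $\FF_p[x]$, and hence divides an element of $W$.

With $r=|V|$, we claim that
$$D_x=\Big\{f\in A:\ \prod_{j=0}^r(f-x^j)\text{ is zero or divides an element of $W$}\Big\}.$$
We have just shown the inclusion $\subseteq$. Suppose that $f\notin D_x$ and the product divides an element of $W$. The elements of $W$ are units of $A'$, so each $f-x^j$ is a unit of $A'$. Since $r+1>|V|$, there are integers $n_j$, not all zero, such that $\prod_j(f-x^j)^{n_j}$ has value $0$ at every $v\in V$. By \eqref{eq:algebraic} this product is algebraic over $k_0$. But it is a nonconstant rational function of $f$ over $k_0$, a contradiction.
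\end{proof}

\noindent
Thus $n\mapsto t^n$ is a counter for $A$, and $\FF_p[t]$ is coded. We fix this counter.

\begin{lemma}\label{lem:powers p}
For every $x\in A$, the map $n\mapsto x^n$ is Diophantine.
\end{lemma}

\begin{proof}
For $x\in D_t$ this is contained in Lemma~\ref{lem:Dx}. Otherwise $x$ and $t$ are algebraically independent. The same lemma shows that the set of powers of $x$ and the set of powers of $xt$ are Diophantine. Now $f=x^n$ iff $f$ is a power of $x$ and $ft^n$ is a power of $xt$.
\end{proof}

\begin{lemma}\label{lem:bound p}
There is a Diophantine degree bound.
\end{lemma}

\begin{proof}
For $v\in\Sigma$ take $\lambda_v$, $\pi_v$ and $S_v$ as in Proposition~\ref{prop:char p}, with $y=(s_1,\dots,s_e,t)$. Fix $m\geq 1$ with $m>v(\lambda_v)$ for all $v\in\Sigma$. Let $B(n,f)$ say that for some power $q$ of $p$ with $q>\max\{1,mn\}$,
$$\big(\pi_v^q,\ f^mt^{q-1-mn}/\Delta_q\big)\in S_v\quad\text{for all $v\in\Sigma$.}$$
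This is Diophantine by Lemma~\ref{lem:powers p}, applied to $t$, to the $s_i$, and to a numerator and a denominator of each $\pi_v$. If $f\in R$ and $\deg f\leq n$, then for large $q$ the polynomial $f^mt^{q-1-mn}$ has degree less than $q$ in each variable, so $B(n,f)$ holds. Conversely, suppose $B(n,f)$ holds and $f\neq 0$. Since $v(\Delta_q)=(q-1)v(t)$, we get
$$m\big(v(f)-nv(t)\big)\geq -v(\lambda_v)>-m\quad\text{for all $v\in\Sigma$.}$$
Hence $v(f)\geq nv(t)$ for all $v\in\Sigma$, that is, $\deg f\leq n$.
\end{proof}

\noindent
Proposition~\ref{prop:criterion} now applies, and the proof of Theorem~\ref{thm:domains} is complete. \qed

\section{Fiber Products and Nilpotent Extensions}\label{sec:general}

\noindent
\emph{In this section $A$ is a f.g.\ ring.} We rebuild $A$ from integral domains in the same order as \cite[Sections~4 and~5]{AKNS}. For an ideal $I$ and $X\subseteq A^m$, let $X+I$ be the set of tuples which are congruent modulo $I$ to a member of $X$. Membership in $I$ is a Diophantine condition, so the preimage in $A^m$ of a p.e.\ subset of $(A/I)^m$ is p.e. In particular, if $A/I$ has the DPRM property and $X$ is listable, then $X+I$ is p.e.

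\subsection{Fiber products}
If $I\cap J=0$, then $A$ is the fiber product of $A/I$ and $A/J$ over $A/(I+J)$.

\begin{lemma}\label{lem:glue}
Let $I$, $J$ be ideals with $I\cap J=0$ such that $A/I$ and $A/J$ have the DPRM property. If $A/(I+J)$ is infinite, or if $A/J$ is finite, then $A$ has the DPRM property.
\end{lemma}

\begin{proof}
Let $X$ be the range of a computable map $f\colon\NN\to A^m$. Suppose first that $A/(I+J)$ is infinite. Then $I+J$ lies in a non-maximal prime ideal $\fp$. Take $a\in A$ whose image in $A/\fp$ is neither zero nor a unit, so that the powers of $a$ are distinct modulo $I+J$. Let $Y=\{(f(n),a^n):n\in\NN\}$. If a tuple is congruent to $(f(n),a^n)$ modulo $I$ and to $(f(n'),a^{n'})$ modulo $J$, then $n=n'$, and the tuple equals $(f(n),a^n)$. So $Y=(Y+I)\cap(Y+J)$ is p.e., and so is its projection $X$.

If $A/J$ is finite, then $X$ is a finite union of listable sets $X'$, each contained in a single residue class $c+J$. Each $X'=(X'+I)\cap(c+J)$ is p.e.
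\end{proof}

\begin{cor}\label{cor:reduced}
If $A$ is infinite and reduced and $\Spec^\circ(A)$ is connected, then $A$ has the DPRM property.
\end{cor}

\begin{proof}
List the minimal primes of $A$ as $\fp_1,\dots,\fp_r$, where $\fp_1,\dots,\fp_l$ are those which are not maximal. The nonempty closed sets $\{\fp\in\Spec^\circ(A):\fp\supseteq\fp_i\}$ with $i\leq l$ cover $\Spec^\circ(A)$. By connectedness we can order them so that each one after the first meets an earlier one. Put $I_j=\fp_1\cap\cdots\cap\fp_j$. For $1<j\leq l$ the ideal $I_{j-1}+\fp_j$ lies in a non-maximal prime ideal, and so has infinite index. For $j>l$ the field $A/\fp_j$ is finite. By Theorem~\ref{thm:domains}, Lemma~\ref{lem:glue} and induction on $j$, each $A/I_j$ has the DPRM property. Finally, $I_r=0$.
\end{proof}

\subsection{Nilpotent extensions}
The next proof uses the Witt polynomial $X^p+pY$, as does \cite[Section~5]{AKNS}.

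\begin{lemma}\label{lem:square zero}
Let $I$ be an ideal with $I^2=0$ and $pI=0$, where $p$ is a prime number. If $A/I$ has the DPRM property, then so does $A$.
\end{lemma}

\begin{proof}
The elements $x^p+py$ with $x,y\in A$ form a subring of $A$, over which $A$ is integral. So $A$ is generated by finitely many elements $b_1,\dots,b_r$ as a module over this subring. The polynomial map
$$P\colon A^{2r}\to A,\qquad P(x,y)=\sum_j(x_j^p+py_j)\,b_j$$
is therefore surjective. By the hypotheses on $I$, its value depends only on the residues of the $x_j$ and $y_j$ modulo $I$. Let $X\subseteq A^m$ be listable, and let $Y\subseteq A^{2rm}$ be its preimage under $P\times\cdots\times P$. Then $Y$ is listable and $Y=Y+I$. So $Y$ is p.e., and so is its image $X$.
\end{proof}

\begin{cor}\label{cor:nilpotent}
Suppose the nilradical $N$ of $A$ is annihilated by a positive integer. If $A/N$ has the DPRM property, then so does $A$.
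\end{cor}

\begin{proof}
If $N\neq 0$, then its last nonzero power has square zero, and has nonzero $p$-torsion for some prime $p$. So $N$ contains a nonzero ideal $I$ as in Lemma~\ref{lem:square zero}. Repeat this with $A/I$ in place of $A$. Since $A$ is noetherian, we reach $A/N$ in finitely many steps, and the lemma applies to each step.
\end{proof}

\subsection{Proof of Theorem A}
The assertion about integral domains was proved in Section~\ref{sec:domains}. Let $A$ be infinite. Corollaries~\ref{cor:reduced} and~\ref{cor:nilpotent} give (3)$\Rightarrow$(1), because dividing by the nilradical does not change $\Spec^\circ(A)$ and leaves the ring infinite.

Assume (1). Transport the ring operations of $\ZZ$ along a computable bijection $\ZZ\to A$ to operations $\oplus$, $\otimes$ on $A$. Their graphs are listable, hence definable in $A$. The original operations of $A$ are computable, hence definable in $(A,{\oplus},{\otimes})\cong\ZZ$. So the two ring structures have the same definable sets, which gives (2). The implication (2)$\Rightarrow$(3) is part of the main theorem of \cite{AKNS}. The last assertion follows from Lemma~\ref{lem:unions}. \qed

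\section{Axiomatization by a Single Sentence}\label{sec:QFA}

\noindent
Call a formula \emph{inductive} if it is a finite conjunction of formulas $\forall y\,(\varphi\to\psi)$, where $y$ is a tuple of variables and $\varphi$, $\psi$ are p.e.\ formulas without parameters; we allow $\psi$ to be the false formula. Inductive formulas are equivalent to $\forall\exists$-formulas. So the corollary in the introduction follows from the next proposition, by taking the sentence $\exists x\,\theta(x)$.

\begin{prop}
Let $A$ be a ring generated by a finite tuple $a$. There is an inductive formula $\theta(x)$, satisfied by $a$ in $A$, such that for every f.g.\ ring $B$ and every tuple $b$ satisfying $\theta$ in $B$, the assignment $a\mapsto b$ extends to an isomorphism $A\to B$.
\end{prop}

\begin{proof}
We always include in $\theta$ a finite set of defining relations for $a$. So $a\mapsto b$ extends to a morphism $h\colon A\to B$, and we must force $h$ to be bijective. If $A$ is finite, write its elements as polynomials in $a$, and let $\theta$ say that the corresponding polynomials in $x$ are distinct and exhaust the ring.

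Suppose next that $A$ is an infinite integral domain. We adapt the usual argument which rules out nonstandard elements in f.g.\ structures; compare \cite[Section~7]{Nies}. Take a computable enumeration $e_0=0,e_1,e_2,\dots$ of $A$ without repetitions. Let $\prec$ be the corresponding ordering of $A$, and $\sigma$ its successor function. Let $\beta(u)$ be the $\prec$-largest among $u$ and all $y-z$ and $yz$ with $y,z\preceq u$, and put $\gamma(u,e_n)=\beta^n(u)$. By Theorem~\ref{thm:domains}, the relation $\prec$ and the graphs of $\sigma$, $\beta$, $\gamma$ are defined by p.e.\ formulas with parameters $a$. Let $\theta(x)$ say that these formulas, with $x$ in place of $a$, define a strict linear ordering and three total functions such that:
\begin{enumerate}
\item $0$ is the least element, and $\sigma(y)$ is the immediate successor of $y$;
\item $u\preceq\beta(u)$, and $y,z\preceq u$ implies $y-z\preceq\beta(u)$ and $yz\preceq\beta(u)$;
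\item $\gamma(u,0)=u$ and $\gamma(u,\sigma(y))=\beta(\gamma(u,y))$;
\item $y\preceq z$ implies $\gamma(u,y)\preceq\gamma(u,z)$.
\end{enumerate}
All of this is expressed by an inductive formula.

Let $b$ satisfy $\theta$ in a f.g.\ ring $B$. Morphisms preserve p.e.\ formulas, so $h(e_n)=\sigma^n(0)$. Thus $h$ is injective, and its image is an initial segment of $B$. Let $u$ be the largest among $1$ and finitely many generators of $B$. By (2), the elements which are $\preceq\beta^n(u)$ for some $n$ form a subring, and this subring is $B$. If there were some $c\in B\setminus h(A)$, then $\beta^n(u)=\gamma(u,\sigma^n(0))\preceq\gamma(u,c)$ for all $n$. So $\gamma(u,c)$ would be the largest element of $B$, contradicting (1). Hence $h$ is bijective.

Now let $A$ be arbitrary. Since $A$ is noetherian, there are ideals $0=I_0\subseteq\cdots\subseteq I_r=A$ and elements $c_j$ such that $I_j=I_{j-1}+Ac_j$ and the ideal $\fq_j=\{y:yc_j\in I_{j-1}\}$ is prime. Note that $\fq_1\cdots\fq_r=0$. Let $\theta_j$ be the formula already constructed for $A/\fq_j$ and the image of $a$. Besides the relations for $a$, let $\theta(b)$ say for each $j$ that the image of $b$ satisfies $\theta_j$ in $B/\fq_jB$, and that
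\begin{equation}\label{eq:colon}
y\,h(c_j)\in I_{j-1}B\ \Longrightarrow\ y\in\fq_jB\qquad\text{for all $y\in B$.}
\end{equation}
Membership in the ideals $\fq_jB$ and $I_{j-1}B$ is a p.e.\ condition in terms of $b$. So $\theta$ is inductive, and it is satisfied by $a$ in $A$.

If $b$ satisfies $\theta$ in a f.g.\ ring $B$, then $h$ induces isomorphisms $A/\fq_j\to B/\fq_jB$. Thus $B=h(A)+\fq_jB$ for each $j$, and substituting repeatedly gives $B=h(A)+\fq_1\cdots\fq_rB=h(A)$. Finally, suppose $h(z)=0$ with $z\neq 0$. Take $j$ minimal with $z\in I_j$. Then $z\in yc_j+I_{j-1}$ for some $y\notin\fq_j$. By \eqref{eq:colon} we have $h(y)\in\fq_jB$, so $y\in\fq_j$, a contradiction.
\end{proof}

\end{document}
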